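\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
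\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\Mir}{Mir}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Canonical bases without symmetrizers]
{Canonical bases for cluster algebras and Kac--Moody algebras without symmetrizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The canonical bases of Gross, Hacking, Keel and Kontsevich require a
skew-symmetrizable exchange matrix. Those of Lusztig and Kashiwara require a
symmetrizable Cartan matrix. We construct canonical bases without either
assumption.

We prove the full Fock--Goncharov conjecture, in the form of a two-sided mirror
theorem, for a class of varieties on which no Poisson structure is assumed. The
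class contains the open Bott--Samelson varieties of every Kac--Moody group. For an
arbitrary generalized Cartan matrix this gives a canonical basis of $U(\fn_-)$ with
non-negative integer structure constants for both the product and the coproduct. It
induces a basis of every maximal integrable highest weight module and of every
Demazure submodule. All Chevalley generators act by non-negative matrices, and the
basis is indexed by lattice points of polyhedral cones.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{The main results}

The duality conjecture of \cite{FG09} asks for a basis of the regular functions on a
cluster variety, indexed by the tropical points of a dual variety. Gross, Hacking,
Keel and Kontsevich \cite{GHKK18} built such bases from scattering diagrams, and
obtained from them bases of the irreducible representations of $\SL_r$. Their
construction starts from a skew-symmetric form, and this form is what keeps walls
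out of the cluster chambers. Cluster algebras as first defined in \cite{FZ02} need
not have such a form. Lie theory has the same restriction. A generalized Cartan
matrix without a symmetrizer has a Kac--Moody group but no Drinfeld--Jimbo quantum
group, so the constructions of Lusztig \cite{Lu93} and Kashiwara \cite{Ka91} do not
apply to it. We show that mirror symmetry produces canonical bases in both
situations.

\begin{definition}\label{seeddef}
A \emph{seed} $\s$ consists of dual lattices $M$ and $N$, a finite set $J$, and
vectors $e_k\in N$, $v_k\in M$ for $k\in J$. We require that
$\langle e_k,v_k\rangle=0$, and that each of the families $(e_k)$ and $(v_k)$
extends to a basis of its lattice. The \emph{exchange matrix} is
$B=(\langle e_j,v_k\rangle)_{j,k\in J}$. The \emph{dual seed} $\s^\vee$ is obtained
by exchanging $M$ with $N$ and $e_k$ with $v_k$.

The algebra $\up(\s)\subset\CC[M]$ consists of the Laurent polynomials $F$ with the
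following property. For each $k\in J$ and $d>0$, the sum of the terms $cz^m$ of $F$
with $\langle e_k,m\rangle=-d$ is divisible by $(1+z^{v_k})^d$. We put
$X_\s=\Spec\up(\s)$ and $P=\sum_k\NN v_k$, where $\NN=\ZZ_{\ge0}$.
\end{definition}

Every integer matrix with zero diagonal is an exchange matrix, for instance of a seed
with principal coefficients (Appendix \ref{app}). When $B$ is sign-skew-symmetric,
$\up(\s)$ is the upper bound of \cite{BFZ05}. When it stays so under all mutations,
$\up(\s)$ is the upper cluster algebra.

\begin{definition}\label{regdef}
A seed $\s$ is \emph{regular} if:
\begin{enumerate}
\item $X_\s$ is smooth and of finite type.
\item For each $k\in J$, $\up(\s)$ contains an element
$I_k=z^{g}(1+z^{v_k}h)$ with $h\in\CC[P]$ and
$\langle e_j,g\rangle=-\delta_{jk}$ for all $j\in J$.
\end{enumerate}
\end{definition}

The elements $I_k$ are modelled on the injective cluster variables used by Qin
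\cite{Q17}.

Keel and Yu \cite{KY23} attach a \emph{mirror algebra} $\Mir(V)$ to each smooth
affine log Calabi--Yau variety $V$ that contains an open torus. It has a basis
$\theta_p$ indexed by the integral tropical points of $V$, and its structure
constants are numbers of rational curves. If $\s^\vee$ is regular, this applies to
$X_{\s^\vee}$, whose integral tropical points form the lattice $M$. For $n\in N$ and
$0\ne F=\sum c_mz^m$ we write
\[
n(F)=\min\{\langle n,m\rangle\mid c_m\neq0\},
\]
and we define $m(W)$ for $m\in M$ and $0\neq W\in\CC[N]$ in the same way.

\begin{theorem}\label{main}
Suppose that $\s$ and $\s^\vee$ are regular.
\begin{enumerate}
\item There are isomorphisms of algebras
\[
\Mir(X_{\s^\vee})\to\up(\s),\ \ \theta_m\mapsto\vartheta_m,\qquad\quad
\Mir(X_{\s})\to\up(\s^\vee),\ \ \theta_n\mapsto\vartheta^\vee_n.
\]
Thus the \emph{theta functions} $\vartheta_m$, $m\in M$, form a basis of $\up(\s)$
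with structure constants in $\NN$.
\item $\vartheta_m=z^m\sum_{v\in P}c_vz^v$ with $c_v\in\NN$ and $c_0=1$.
\item $n(\vartheta_m)=m(\vartheta_n^\vee)$ for all $m\in M$ and $n\in N$.
\item If $\vartheta_m$ occurs in the expansion of $F\in\up(\s)$, then its Newton
polytope is contained in that of $F$.
\item A regular function on $X_\s$ which restricts to a character of some open torus
is a scalar multiple of a theta function. Consider any cluster reached from $\s$ by
mutations through sign-skew-symmetric matrices. Its cluster monomials are theta
functions, and every $\vartheta_m$ is a Laurent polynomial in it with coefficients
in $\NN$.
\item Suppose that $\s'$ and its dual are also regular. Then every isomorphism of
$\CC$-algebras $\up(\s')\to\up(\s)$ sends theta functions to scalar multiples of
theta functions.
\end{enumerate}
\end{theorem}

Part (1) is the full Fock--Goncharov conjecture in this setting. It also shows that
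$X_\s$ is the mirror of its own mirror. Smoothness alone would not give the theorem:

\begin{example}
Let $B=\left(\begin{smallmatrix}0&-1\\-1&0\end{smallmatrix}\right)$. Changing the
sign of $v_2$ does not change $\up(\s)$, so $X_\s$ and $X_{\s^\vee}$ are smooth
cluster varieties of type $A_2$. Take $m$ with
$\langle e_1,m\rangle=\langle e_2,m\rangle=-1$. Suppose that
$z^mh(z^{v_1},z^{v_2})\in\up(\s)$ for a non-zero polynomial $h$ of degrees $d_1,d_2$
in its two variables. The divisibility conditions give $d_1>d_2$ and $d_2>d_1$. So
no element of $\up(\s)$ has the form required of $\vartheta_m$ in (2).
\end{example}

Our examples come from words. Let $(a_{ij})_{i,j\in I}$ be a generalized Cartan
matrix, and let $\bi=(i_1,\dots,i_\ell)$ be any word in $I$. Write $k^+$ and $k^-$
for the next and the previous position carrying the letter $i_k$, when they exist.
The seed $\s_\bi$ has $M=\ZZ^\ell$, with monomials written
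$t^m=t_1^{m_1}\cdots t_\ell^{m_\ell}$. Its index set $J$ consists of the $k$ for
which $k^+$ exists, and
\begin{equation}\label{wordseed}
t^{v_k}=t_{k^+}/t_k,\qquad
\langle e_k,m\rangle=-m_k-m_{k^+}-\sum_{k<l<k^+}a_{i_ki_l}\,m_l .
\end{equation}
The exchange matrices are of the kind introduced in \cite{BFZ05}, and the forms
$-e_k$ appear in \cite{NZ97}.

\begin{theorem}\label{words}
For every generalized Cartan matrix and every word $\bi$, both $\s_\bi$ and
$\s_\bi^\vee$ are regular. The same holds for every seed whose exchange matrix is
acyclic and sign-skew-symmetric.
\end{theorem}

For skew-symmetrizable matrices the theta basis is due to \cite{GHKK18}. In the
skew-symmetric case \cite{KY23} identifies it with the basis defined by counting
curves. Reciprocity (3) and valuative independence (4) were conjectured in
\cite{GHKK18}, and proved for skew-symmetrizable data by Cheung, Magee, Mandel and
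Muller \cite{CMMM25}. Without a symmetrizer, Huang and Li \cite{HL18} proved Laurent
positivity for acyclic matrices by unfolding. Li and Pan \cite{LP22} treat it for all
totally sign-skew-symmetric matrices by a recursion on Newton polytopes, from which
they also build a polytope basis. So we do not claim positivity of cluster variables
as new. Fei \cite{Fe26} has recently studied theta functions, intrinsic mirrors and
reciprocity for Laurent phenomenon algebras. We have not compared his hypotheses with
ours, and that work may cover some cases of Theorem \ref{main}.

\subsection{Outline of the proof}

We do not use scattering diagrams. Positivity and associativity come from the theorem
of Keel and Yu, which assumes no Poisson structure. Our task is to identify their
algebra.

In \S\ref{seedsec} we describe the geometry of $X_\s$. In \S\ref{curvesec} we state
the theorem of Keel and Yu and derive four properties of their counts. The most
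important is their convexity inequality, which attaches a constraint on the
multiplication rule to every regular function on $X_{\s^\vee}$.

In \S\ref{thetasec} we apply this inequality to the functions $I_k$ of the dual seed.
The resulting bound does the job of the skew-symmetric form. It shows that the mirror
algebra contains a polynomial ring of cluster monomials, and that every $\theta_m$ is
a Laurent polynomial in them. A reduction to the case $|J|=1$ places these Laurent
polynomials in $\up(\s)$.

In \S\ref{dualsec} we use convexity on $X_\s$ and on $X_{\s^\vee}$ together. The two
inequalities combine to show that $\vartheta_m$ has the smallest Newton polytope
among all regular functions with leading exponent $m$. The rest of Theorem \ref{main}
follows from this. Theorem \ref{words} is proved in \S\ref{wordsec} and Appendix
\ref{app}.

\subsection{Applications to Kac--Moody algebras}

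Let $\fg$ be the Kac--Moody algebra of an arbitrary generalized Cartan matrix,
defined by the Serre relations as in \cite{Ku02}. Write $E_i,F_i,H_i$ for its
Chevalley generators, with $\alpha_j(H_i)=a_{ij}$. For a dominant integral weight
$\lambda$ put $\lambda_i=\lambda(H_i)$, and let
\[
L(\lambda)=U(\fn_-)\Big/\sum_iU(\fn_-)F_i^{\lambda_i+1}
\]
be the maximal integrable module, with highest vector $v_\lambda$. Let $\cO$ be the
graded dual of $U(\fn_-)$. It is a commutative Hopf algebra, and it is the union of
the graded duals $L(\lambda)^\vee$. Each word gives a homomorphism
\[
\rho_\bi:\cO\to\CC[t_1,\dots,t_\ell],\qquad
\rho_\bi(\xi)=\xi\big(\exp(t_1F_{i_1})\cdots\exp(t_\ell F_{i_\ell})\big).
\]
Let $*$ denote the anti-automorphism of $U(\fn_-)$ that fixes each $F_i$, and also
its transpose. Define a derivation $\partial_i$ of $\cO$ by
$(\partial_i\xi)(x)=\xi(F_ix)$, and let $\varepsilon_i(\xi)$ be the largest $a$ with
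$\partial_i^a\xi\ne0$.

\begin{theorem}\label{KM}
There is a unique basis $\BB$ of $\cO$ such that, for every word $\bi$ and every
$b\in\BB$, the polynomial $\rho_\bi(b)$ is zero or a theta function of $\s_\bi$. It
consists of weight vectors, and it has the following properties.
\begin{enumerate}
\item The product and the coproduct of $\cO$ have structure constants in $\NN$.
\item $\BB$ is stable under $*$, and it is perfect in the sense of \cite{BK07}. That
is, each $\ker\partial_i^a$ is spanned by a subset of $\BB$, and if
$\varepsilon_i(b)=a>0$ then $\partial_ib-ab'\in\ker\partial_i^{a-1}$ for some
$b'\in\BB$.
\item Apply the dual basis of $U(\fn_-)$ to $v_\lambda$. The non-zero vectors
obtained form a basis of $L(\lambda)$, and each Demazure submodule is spanned by a
subset of them.
\item In this basis of $L(\lambda)$, all the operators $E_i^a/a!$ and $F_i^a/a!$ have
matrix entries in $\NN$.
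\item For each word $\bi$, the elements of $\BB$ not killed by $\rho_\bi$ are indexed
by the lattice points of a rational polyhedral cone $\Xi_\bi\subset\mathbb R^\ell$.
\end{enumerate}
\end{theorem}

Call a word \emph{$d$-long} if it contains every word of length $d$ as a subsequence.

\begin{corollary}\label{tensor}
Let $\bi$ be $d$-long with $d\geq1$, and let $\beta$ be a sum of at most $d$ simple
roots. The dimension of the weight $\lambda+\mu-\beta$ part of the
$\fn_-$-coinvariants of $L(\mu)\otimes L(\lambda)$ is the number of lattice points
$m$ in a polytope contained in $\Xi_\bi$. This polytope is cut out by conditions that
are linear in $(m,\lambda,\mu,\beta)$.
\end{corollary}

For symmetrizable $\fg$ these dimensions are the tensor product multiplicities, and
in finite type such formulas go back to \cite{BZ01}. In finite type the
Mirkovi\'c--Vilonen basis is a positive biperfect basis \cite{BKK21}. In
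symmetrizable type the simple modules of quiver Hecke algebras give positive perfect
bases \cite{LV11,KK12}, which depend on auxiliary choices. We expect that ungraded
quiver Hecke algebras give another route to perfect bases in general. For arbitrary
matrices, the character formulas are due to Kumar and Mathieu \cite{Ku02,Ma88}, and a
path model for the crystals is given in \cite{JL09}. Theorem \ref{KM} supplies, for
every matrix, one distinguished basis that depends on no choices and is tied to all
the cluster structures $\s_\bi$ at once.

\begin{remark}
These results do not replace \cite{GHKK18}, which needs neither smoothness nor finite
generation and gives a combinatorial rule for the structure constants. We do not
treat all totally sign-skew-symmetric matrices, and we construct no quantization.
Theorem \ref{KM}, by contrast, has no hypotheses on the generalized Cartan matrix.
\end{remark}

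\section{Seeds and their varieties}\label{seedsec}

Fix a seed $\s$. Choose $f_k\in M$ with $\langle e_j,f_k\rangle=\delta_{jk}$, and put
$A_k=z^{f_k}$. For $J'\subset J$, the \emph{subseed} $\s_{J'}$ has the same lattices
and keeps only the pairs $(e_k,v_k)$ with $k\in J'$. We put
$P_{J'}=\sum_{k\in J'}\NN v_k$.

Since $v_k$ is primitive, $1+z^{v_k}$ is irreducible. Write $F=\sum_dF_d$, where
$F_d$ collects the terms $cz^m$ with $\langle e_k,m\rangle=d$, and set
\[
\nu_k(F)=\min_d\big(d+\ord_{1+z^{v_k}}F_d\big).
\]
This is a discrete valuation, and $\up(\s)$ is the set of $F\in\CC[M]$ with
$\nu_k(F)\ge0$ for all $k$. For a single index we have
\begin{equation}\label{rankone}
\up(\s_{\{k\}})=\CC[e_k^\perp]\big[A_k,\ (1+z^{v_k})/A_k\big].
\end{equation}
The spectrum of this ring is smooth, and $\nu_k$ is the order of vanishing along the
prime divisor $A_k=0$. The invariant volume form $\Omega$ of the torus
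$T=\Spec\CC[M]$ extends over this divisor without zero or pole, because
\[
d\log A_k\wedge d\log z^{v_k}=z^{-v_k}\,dA_k\wedge d\big((1+z^{v_k})/A_k\big).
\]

\begin{lemma}\label{geometry}
Let $\s$ be regular.
\begin{enumerate}
\item Each subseed $\s_{J'}$ is regular, and $X_{\s_{J'}}$ is the open subset of
$X_\s$ on which $A_k\ne0$ for all $k\notin J'$. In particular $T$ is open in $X_\s$.
\item $X_\s\setminus T$ is a union of prime divisors $D_k$, $k\in J$, with
$\ord_{D_k}=\nu_k$. The divisor of $z^m$ is $\sum_k\langle e_k,m\rangle D_k$.
\item $X_\s$ is log Calabi--Yau, with volume form $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\nu_j(A_k)=\delta_{jk}$, inverting $A_k$ removes exactly the condition
$\nu_k\ge0$. This identifies $X_{\s_{J'}}$. The ring $\up(\s_{J'})$ is graded by
$M/\ZZ P_{J'}$. So for $k\in J'$ it contains the part of $I_k$ supported on
$g+P_{J'}$, and this part has the required form. This proves (1).

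The ring $\up(\s)$ is the intersection of the valuation rings of the $\nu_k$ and of
the prime divisors of $T$. Every height one prime of a Krull domain occurs in any
such presentation, and the height one primes already cut out the domain. No $\nu_k$
can be omitted, since $A_k^{-1}$ satisfies all the other conditions. This proves (2).

By (2) and the calculation above, $\Omega$ has no zero or pole on $X_\s$. It has at
most simple poles on any compactification. Every log pluricanonical form on $X_\s$
restricts to one on $T$, and so is a multiple of a power of $\Omega$. This proves
(3).
\end{proof}

\section{The mirror algebra and convexity}\label{curvesec}

Let $V$ be a smooth affine log Calabi--Yau variety over $\CC$. Its set of integral
tropical points consists of the zero valuation and the positive integer multiples of
the divisorial valuations along which the volume form has a pole. This set depends
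only on $V$. Any open torus $T^\vee=\Spec\CC[N]\subset V$ identifies it with $M$, the
point $m$ being the valuation $W\mapsto m(W)$. We write $w^n$ for the characters of
$T^\vee$.

Let $p,q,r\in M$. Give the field $\CC(V)(\epsilon)$ the monomial valuation with
$\val(w^n\epsilon^a)=\langle n,r\rangle+a$. Let $K$ be a complete algebraically
closed extension of it, and let $\eta\in V(K)$ be the tautological point. Let $\zeta$
be the coordinate on $\PP^1_K$.

\begin{definition}
A \emph{curve of type $(p,q,r)$} is a rational map
$\phi:\PP^1_K\dashrightarrow V_K$ such that:
\begin{enumerate}
\item $\phi(1)=\eta$.
\item $\phi$ is regular away from $0,\epsilon,\infty$, and at these points it has
contact $p$, $q$, $-r$ respectively.
\item $\phi(\zeta)\in T^\vee$ whenever $1\le|\zeta|<\infty$.
\end{enumerate}
Contact $0$ at a point means that $\phi$ is regular there. For $a>0$, contact
$a\cdot\ord_D$ refers to a simple normal crossing compactification that has $D$ as a
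boundary component. It means that at this point $\phi$ meets $D$ with multiplicity
$a$ and meets no other boundary component.
\end{definition}

These curves have generic modulus and pass through the generic point of $V$. They
therefore meet each boundary divisor at its generic point, and they do not depend on
the compactification \cite[Definition 1.1 and \S3]{KY23}. So contact $p\neq0$ is
equivalent to the condition that $\phi^*W$ has order $p(W)$ at that point for every
$W\in\CC(V)^\times$. The following test is sufficient. As $n$ runs over a basis of
$N$, the functions $\phi^*w^n$ should have orders $\langle n,p\rangle$, and their
leading coefficients should be algebraically independent over $\CC$.

\begin{theorem}[Keel--Yu]\label{KY}
The number $\alpha(p,q,r)$ of curves of type $(p,q,r)$ is finite, and for fixed $p,q$
it vanishes for all but finitely many $r$. The rule
$\theta_p\theta_q=\sum_r\alpha(p,q,r)\theta_r$ defines a commutative associative
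$\CC$-algebra $\Mir(V)$ with unit $\theta_0$. This algebra and its basis, indexed by
the integral tropical points, depend only on $V$ and not on $T^\vee$.
\end{theorem}

This is \cite[Theorem 1.2, Remark 1.3, Definition 1.5 and Theorem 1.6]{KY23}, after
summing over curve classes. Part (2) of the next proposition is also due to Keel and
Yu. We include the short proof in the present coordinates.

\begin{proposition}\label{counts}
Let $\s^\vee$ be regular and let $V=X_{\s^\vee}$.
\begin{enumerate}
\item If $\alpha(p,q,r)\neq0$ then $r\in p+q+P$. Moreover $\alpha(p,q,p+q)=1$.
\item If $\alpha(p,q,r)\ne0$ then $r(W)\ge p(W)+q(W)$ for all
$0\ne W\in\up(\s^\vee)$.
\item If $r\in p+q+P_{J'}$, then $\alpha(p,q,r)$ is the same for $\s$ and for
$\s_{J'}$.
\item If $\s=\s_1\oplus\s_2$ with $\s_1^\vee$ and $\s_2^\vee$ regular, then each
structure constant is the product of those of the two summands.
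\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $D_k^\vee\subset V$ be the divisors of Lemma \ref{geometry}, so that $w^n$
has divisor $\sum_k\langle n,v_k\rangle D_k^\vee$. Let $\gamma_k\ge0$ be the degree
of $\phi^*D_k^\vee$ on the locus where $\phi$ is regular. Each $\phi^*w^n$ has a
divisor of degree zero, so
\begin{equation}\label{balance}
r=p+q+\sum_k\gamma_kv_k .
\end{equation}
If $r=p+q$ then every $\gamma_k$ vanishes, which forces
\[
\phi^*w^n=w^n(\eta)\,\zeta^{\langle n,p\rangle}
\Big(\frac{\zeta-\epsilon}{1-\epsilon}\Big)^{\langle n,q\rangle}.
\]
By the test above this formula does define a curve of type $(p,q,p+q)$.

(2) If $r=0$, then $\phi^*W$ is non-zero and regular away from $0$ and $\epsilon$, so
$p(W)+q(W)\le0$. Suppose $r\ne0$. All finite zeros and poles of $\phi^*w^n$ lie in
the disc $|\zeta|<1$, and its order at $\infty$ is $-\langle n,r\rangle$. Hence
\[
\phi^*w^n=w^n(\eta)\,\zeta^{\langle n,r\rangle}(1+R_n),
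\]
where $R_n$ has Gauss norm less than $1$. Let $W_0$ be the sum of the terms $cw^n$ of
$W$ with $\langle n,r\rangle=r(W)$. By the choice of valuation on $K$ we have
$\val W_0(\eta)=r(W)$. So $\phi^*W$ equals $W_0(\eta)\zeta^{r(W)}$ up to a term of
smaller Gauss norm. It follows that the orders of $\phi^*W$ at the points of the disc
$|\zeta|<1$ add up to $r(W)$. The order is at least $p(W)$ at $0$, at least $q(W)$ at
$\epsilon$, and non-negative elsewhere in the disc.

(3) By \eqref{balance}, every curve of this type misses $D_k^\vee$ for $k\notin J'$.
By Lemma \ref{geometry}(1), the two seeds therefore count the same curves.

(4) Here $V=V_1\times V_2$. Compactify $V$ by blowing up boundary strata in a product
of compactifications. A map to $V$ is a pair of maps. It has contact $(p_1,p_2)$ at a
point exactly when its components have contacts $p_1$ and $p_2$. The other two
conditions are also imposed on each component separately. The valuation on $K$
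restricts to the prescribed one for each factor, and enlarging $K$ does not change
the counts.
\end{proof}

\section{Theta functions as Laurent polynomials}\label{thetasec}

In this section we assume only that $\s^\vee$ is regular. For each $k$, fix an
element $I_k^\vee=w^{n_k}(1+w^{e_k}h_k)$ of $\up(\s^\vee)$ as in Definition
\ref{regdef}. Thus $\langle n_k,v_j\rangle=-\delta_{jk}$, and the exponents of $h_k$
lie in $\sum_j\NN e_j$. Put
\[
C=\{m\in M\mid\langle e_k,m\rangle\ge0\text{ for all }k\},\qquad
d_k(m)=-m(1+w^{e_k}h_k).
\]
The function $d_k$ vanishes on $C$. If $f\in C$ and $\langle e_k,f\rangle>0$, then
for each $m$ we have $d_k(m+Lf)=0$ for all large $L$.

\begin{lemma}\label{bound}
If $r=p+q+\sum\gamma_kv_k$ and $\alpha(p,q,r)\ne0$, then
$\gamma_k\le d_k(p)+d_k(q)$ for all $k$.
\end{lemma}

\begin{proof}
By Proposition \ref{counts}(2),
\[
\langle n_k,p+q\rangle-\gamma_k=\langle n_k,r\rangle\ge r(I_k^\vee)
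\ge p(I_k^\vee)+q(I_k^\vee)=\langle n_k,p+q\rangle-d_k(p)-d_k(q).\qedhere
\]
\end{proof}

\begin{construction}\label{theta}
By Lemma \ref{bound} and Proposition \ref{counts}(1), $\theta_p\theta_q=\theta_{p+q}$
for $p,q\in C$. So $z^p\mapsto\theta_p$ embeds the monoid ring $\CC[C]$ in
$\Mir(X_{\s^\vee})$.

Let $f\in M$ satisfy $\langle e_k,f\rangle>0$ for all $k$. By Lemma \ref{bound}, the
product $\theta_m\theta_{Lf}$ involves only basis elements $\theta_{m+v+Lf}$ with $v$
in a finite subset of $P$ that does not depend on $L$. For large $L$ all these
indices lie in $C$. Hence the localization of $\Mir(X_{\s^\vee})$ at the elements
$\theta_p$, $p\in C$, equals the localization of $\CC[C]$, which is $\CC[M]$. Let
$\vartheta_m$ be the image of $\theta_m$. For any such $f$ and all large $L$,
\begin{equation}\label{formula}
\vartheta_m=\sum_{v\in P}\alpha(m,Lf,m+v+Lf)\,z^{m+v}.
\end{equation}
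This proves Theorem \ref{main}(2). It follows that the $\vartheta_m$ are linearly
independent, so $\Mir(X_{\s^\vee})\to\CC[M]$ is injective.
\end{construction}

We write $\vartheta_m^{J'}$ for the theta functions of the subseed $\s_{J'}$.

\begin{proposition}\label{freeze}
\begin{enumerate}
\item If $\langle e_k,p\rangle=0$ for all $k$, then $\vartheta_{m+p}=z^p\vartheta_m$.
\item $\vartheta_m^{J'}$ is the sum of the terms of $\vartheta_m$ with exponent in
$m+P_{J'}$.
\item $\vartheta_m$ is a linear combination of the $\vartheta_{m'}^{J'}$ with
coefficients in $\NN$.
\item The theta functions of a direct sum are the products of those of the summands.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Both $p$ and $-p$ lie in $C$, so $\theta_p\theta_{-p}=1$. Write
$\theta_p\theta_m=\theta_{m+p}+R$ and $\theta_{-p}\theta_{m+p}=\theta_m+R'$, where
$R$ and $R'$ have non-negative coefficients. Then $R'+\theta_{-p}R=0$, so $R=0$.

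Parts (2) and (4) follow from \eqref{formula} and Proposition \ref{counts}(3),(4).

(3) Let $f=\sum_{k\notin J'}f_k\in C$. The product $z^{Lf}\vartheta_m$ is an
$\NN$-linear combination of functions $\vartheta_{m+v+Lf}$, with $v$ in a finite set
that does not depend on $L$. For large $L$ we have $d_k(m+v+Lf)=0$ for all these $v$
and all $k\notin J'$. By \eqref{formula} and Lemma \ref{bound}, the exponents of
$\vartheta_{m+v+Lf}$ then lie in $m+v+Lf+P_{J'}$. So (2), and (1) applied to
$\s_{J'}$, give
\[
\vartheta_{m+v+Lf}=\vartheta^{J'}_{m+v+Lf}=z^{Lf}\vartheta^{J'}_{m+v}.
\]
Now divide by $z^{Lf}$.
\end{proof}

\begin{proposition}\label{inup}
Every $\vartheta_m$ lies in $\up(\s)$.
\end{proposition}

\begin{proof}
Since $\up(\s)=\bigcap_k\up(\s_{\{k\}})$, Proposition \ref{freeze}(3) lets us assume
that $J$ has one element. We drop the index, and take $I^\vee=w^{n_0}(1+w^e)$ with
$\langle n_0,v\rangle=-1$. Then $d(-f)=1$, so Lemma \ref{bound} gives
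$\theta_{-f}\theta_f=1+\alpha(-f,f,v)\theta_v$.

A curve of type $(-f,f,v)$ meets $D^\vee$ once, at a point $\zeta_1$ with
$|\zeta_1|<1$. So it has the form
\[
\phi^*w^n=w^n(\eta)
\Big(\frac{\zeta-\epsilon}{(1-\epsilon)\zeta}\Big)^{\langle n,f\rangle}
\Big(\frac{\zeta-\zeta_1}{1-\zeta_1}\Big)^{\langle n,v\rangle}.
\]
By \eqref{rankone} for $\s^\vee$, this map is regular at $\zeta_1$ exactly when
$\phi^*w^e$ takes the value $-1$ there. Put $c=w^e(\eta)$. The only solution is
$\zeta_1=c\epsilon/(1+c-\epsilon)$. It has valuation $1$, and it differs from $0$ and
$\epsilon$. Extend $e$ to a basis of $N$. At each of $0,\epsilon,\infty$, the leading
coefficient of $\phi^*w^e$ lies in $c\cdot\CC(\epsilon)^\times$. For the other basis
vectors $n$ it lies in $w^n(\eta)\cdot\CC(c,\epsilon)^\times$. These coefficients are
algebraically independent, so the contacts are as required. Thus $\alpha(-f,f,v)=1$
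and $\vartheta_{-f}=z^{-f}(1+z^v)$.

On the half-space $\langle e,m\rangle\le0$ we have $m(I^\vee)=\langle n_0+e,m\rangle$,
and $\langle n_0+e,v\rangle=-1$. So Proposition \ref{counts}(1),(2) gives
$\theta_p\theta_q=\theta_{p+q}$ on this half-space. Hence
$\vartheta_m=z^m(1+z^v)^{-\langle e,m\rangle}$ when $\langle e,m\rangle\le0$, and
$\vartheta_m=z^m$ otherwise.
\end{proof}

\section{Reciprocity and the full Fock--Goncharov conjecture}\label{dualsec}

Now assume that both $\s$ and $\s^\vee$ are regular. Then \S\ref{thetasec} gives
functions $\vartheta_m\in\up(\s)$ and $\vartheta_n^\vee\in\up(\s^\vee)$.

Call an exponent $m$ of $F\in\CC[M]$ \emph{leading} if $\langle g,m\rangle=g(F)$ for
some $g\in N$ that is positive on every $v_k$. Leading exponents of $W\in\CC[N]$ are
defined in the same way, using the $e_k$. In particular $m$ is a leading exponent of
$\vartheta_m$, and $n$ is a leading exponent of $\vartheta_n^\vee$.

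\begin{proposition}\label{newton}
Let $m$ be a leading exponent of $F\in\up(\s)$. Then for all $n\in N$,
\begin{equation}\label{chain}
n(\vartheta_m)\ \ge\ m(\vartheta_n^\vee)\ \ge\ n(F).
\end{equation}
In particular $\Newt(\vartheta_m)\subset\Newt(F)$.
\end{proposition}

\begin{proof}
We first show that if $n$ is a leading exponent of $W\in\up(\s^\vee)$, then
\begin{equation}\label{half}
n(\vartheta_p)\ge p(W)\quad\text{for all }p\in M.
\end{equation}
Choose $f\in M$, positive on every $e_k$, with $f(W)=\langle n,f\rangle$. Suppose that
$z^{p+v}$ occurs in $\vartheta_p$. By \eqref{formula}, $\alpha(p,Lf,r)\ne0$ for large
$L$, where $r=p+v+Lf$. Proposition \ref{counts}(2) gives
\[
\langle n,p+v\rangle+L\langle n,f\rangle=\langle n,r\rangle\ge r(W)
\ge p(W)+L\langle n,f\rangle .
\]
This proves \eqref{half}. Taking $W=\vartheta_n^\vee$ and $p=m$ gives the first
inequality in \eqref{chain}. The second is \eqref{half} for the dual seed, applied to
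$F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (2) was proved in Construction \ref{theta}. Part (3) is \eqref{chain} with
$F=\vartheta_m$.

For (1) and (4), fix $g\in N$ positive on every $v_k$, and let
$0\neq F=\sum c_mz^m\in\up(\s)$. Subtract $c_m\vartheta_m$ from $F$ for each exponent
$m$ with $\langle g,m\rangle=g(F)$, and call the result $F'$. It lies in $\up(\s)$ by
Proposition \ref{inup}. If $F'\ne0$, then $\Newt(F')\subset\Newt(F)$ by Proposition
\ref{newton}, and $g(F')>g(F)$. Since $g$ is bounded on $\Newt(F)$, repeating this
step reaches zero. So $F$ is a finite linear combination of theta functions whose
Newton polytopes lie in $\Newt(F)$. Together with Construction \ref{theta} this
proves (1) and (4). The same procedure shows that the theta functions form a
$\ZZ$-basis of $\up(\s)\cap\ZZ[M]$.

For (5), let $F$ restrict to a character of an open torus $T'\subset X_\s$, and let
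$\vartheta_m$ occur in $F$. By (4), $n(\vartheta_m)\ge n(F)$ for every integral
tropical point $n$ of $X_\s$. These points are also the cocharacters of $T'$. So the
Newton polytope of $\vartheta_m$ on $T'$ is contained in that of $F$, which is a
point. Hence $F=c\,\vartheta_m$ for a scalar $c$.

Now consider a cluster as in the statement. The vectors $v_k$ are the columns of an
extended exchange matrix of full rank. So each mutation preserves the upper bound over
$\ZZ$, by \cite[Theorem 1.5 and Proposition 1.8]{BFZ05}, whose proofs involve one
mutation at a time. The cluster therefore defines an open torus in $X_\s$, and each of
its cluster monomials has the form $c\,\vartheta_m$. Integrality in the initial and in
the final cluster shows that $c$ and $c^{-1}$ are integers. Cluster monomials are
subtraction-free expressions in the initial variables, so $c=1$. Finally, any
$\vartheta_m$ times a suitable cluster monomial is a linear combination of monomials
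of this cluster. The coefficients are structure constants, so they lie in $\NN$.

For (6), let $\psi:\up(\s')\to\up(\s)$ be an isomorphism. It gives a bijection
$n\mapsto n'$ from $N$ to $N'$, defined by $n'(F)=n(\psi F)$. By Theorem \ref{KY} and
(1), there is an isomorphism $\psi^\vee:\up(\s'^{\,\vee})\to\up(\s^\vee)$ sending
$\vartheta^\vee_{n'}$ to $\vartheta^\vee_n$. Apply the same reasoning to $\psi^\vee$.
We get a bijection $m\mapsto m'$ with $m'(W)=m(\psi^\vee W)$, and an isomorphism
$\chi:\up(\s')\to\up(\s)$ sending $\vartheta_{m'}$ to $\vartheta_m$. Using (3) for
both seeds,
\[
n(\psi\vartheta_{m'})=n'(\vartheta_{m'})=m'(\vartheta^\vee_{n'})
=m(\vartheta^\vee_n)=n(\vartheta_m).
\]
So the automorphism $\sigma=\psi\chi^{-1}$ of $\up(\s)$ preserves the Newton polytope
of every theta function. For $m\in C$ this says that $\sigma(z^m)=c(m)z^m$ for a
scalar $c(m)$. Since $C$ generates $M$, the same formula holds on all of $M$, with
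$c$ a character. The automorphism $\sigma$ preserves the divisor $D_k$ of $A_k$, so
$\nu_k(1+c(v_k)z^{v_k})=1$. This forces $c(v_k)=1$. Therefore
$\psi(\vartheta_{m'})=\sigma(\vartheta_m)=c(m)\vartheta_m$.
\end{proof}

The following is the analogue of the extension theorem of \cite{CMMM25}.

\begin{corollary}\label{extend}
If $\vartheta_m^{J'}$ lies in $\up(\s)$, then it equals $\vartheta_m$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{newton} with $F=\vartheta_m^{J'}$. All exponents of
$\vartheta_m$ then lie in $m+P_{J'}$, and Proposition \ref{freeze}(2) applies.
\end{proof}

\section{Seeds from Bott--Samelson varieties}\label{wordsec}

\subsection{Coordinates}

We use the Kac--Moody group of \cite[Chapter 6]{Ku02}, which is defined for every
generalized Cartan matrix and acts on each $L(\lambda)$. It has a torus $H$, a
pro-unipotent subgroup $\cU$, a Borel subgroup $\cB=H\cU$, minimal parabolic subgroups
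$\cP_i$, and homomorphisms $\varphi_i:\SL_2\to\cP_i$. Put $x_i(a)=\exp(aE_i)$ and
$y_i(a)=\exp(aF_i)$. We have $\cU=x_i(\CC)\ltimes\cU^i$, where $\cU^i$ is normal in
$\cP_i$. Let $\Delta_i(g)$ be the coefficient of $v_{\omega_i}$ in $gv_{\omega_i}$,
where $\omega_i$ is a fundamental weight.

Set $S_i(u)=\varphi_i\left(\begin{smallmatrix}u&-1\\1&0\end{smallmatrix}\right)$. Then
\begin{equation}\label{sl2}
x_i(a)S_i(u)=S_i(u+a),\qquad
S_i(u)=y_i(1/u)\,u^{H_i}\,x_i(-1/u)\quad(u\ne0).
\end{equation}
Fix a word $\bi$ of length $\ell$, and put
\[
g_k=S_{i_1}(u_1)\cdots S_{i_k}(u_k),\qquad
A_k=\Delta_{i_k}(g_k)\in\CC[u_1,\dots,u_k].
\]
We read $A_{k^-}$ as $1$ when $k^-$ does not exist. In symmetrizable type these
coordinates and the next proposition are known; see \cite{BZ97,BFZ05,SW21}. We give
proofs that use only \eqref{sl2}.

The element $S_i(u)$ fixes $v_{\omega_j}$ for $j\ne i$, and it sends $v_{\omega_i}$ to
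$uv_{\omega_i}+F_iv_{\omega_i}$. So $\Delta_j(g_k)=\Delta_j(g_{k-1})$ for $j\ne i_k$,
and
\begin{equation}\label{triangular}
A_k=u_kA_{k^-}+(\text{a polynomial in }u_1,\dots,u_{k-1}).
\end{equation}
Hence the locus where all $A_k$ are non-zero is a torus with coordinates
$A_1,\dots,A_\ell$. We claim that on this torus
\begin{equation}\label{gauss}
g_k=y_{i_1}(t_1)\cdots y_{i_k}(t_k)\,h_k\,n_k,\qquad
h_k=\prod_j\Delta_j(g_k)^{H_j},\qquad n_k\in\cU,
\end{equation}
where
\begin{equation}\label{ansatz}
t_k=\frac{\Pi_k}{A_{k^-}A_k},\qquad
\Pi_k=\prod_{j\ne i_k}\Delta_j(g_k)^{-a_{ji_k}}.
\end{equation}
Assume this for $k-1$, put $i=i_k$, and let $n_{k-1}\in x_i(a)\,\cU^i$. Then
$n_{k-1}S_i(u_k)\in S_i(u')\,\cU^i$ with $u'=u_k+a$, and so $A_k=A_{k^-}u'$. The second
formula in \eqref{sl2} now gives \eqref{gauss}, with $h_k=h_{k-1}(u')^{H_i}$ and
$t_k^{-1}=\alpha_i(h_{k-1})u'$. The last equation is \eqref{ansatz}.

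The substitution \eqref{ansatz} is monomial and triangular, with diagonal exponents
$-1$. So it identifies our torus with $\Spec\CC[M]$. For $k\in J$ the exponent of $A_k$
in $t^m$ is the number $\langle e_k,m\rangle$ of \eqref{wordseed}. Thus $\s_\bi$ is a
seed, and the notation $A_k$ agrees with \S\ref{seedsec}. The remaining $A_k$, which we
call \emph{frozen}, are the functions $\Delta_j(g_\ell)$ for the letters $j$ of $\bi$.

\begin{proposition}\label{ring}
$\up(\s_\bi)=\CC[u_1,\dots,u_\ell]\big[\Delta_j(g_\ell)^{-1}:j\in I\big]$.
\end{proposition}

\begin{proof}
Let $i=i_l$. By \eqref{gauss}, the coefficient of $F_iv_{\omega_i}$ in
$g_lv_{\omega_i}$ is $A_l$ times the sum of the $t_p$ with $p\le l$ and $i_p=i$. This
coefficient is a polynomial in $u$. For $k\in J$, comparing $l=k^+$ with $l=k^-$ shows
that $A_k'=A_{k^-}A_{k^+}(t_k+t_{k^+})$ is a polynomial in $u$. By \eqref{ansatz},
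\begin{equation}\label{exchange}
A_kA_k'=A_{k^+}\Pi_k+A_{k^-}\Pi_{k^+}.
\end{equation}

We show by induction on $l$ that $A_l$ is irreducible. The $A_l$ are pairwise
non-proportional by \eqref{triangular}. If $l^-$ does not exist, $A_l$ is monic and
linear in $u_l$. Otherwise let $k=l^-$. If $A_l$ were reducible, then $A_k$ would
divide it, by \eqref{triangular}. By \eqref{exchange}, $A_k$ would then divide
$A_{k^-}\Pi_l$. This is impossible, because $A_{k^-}\Pi_l$ is a product of $A_p$ with
$p<l$ and $p\ne k$.

It remains to show that $\ord_{A_k}=\nu_k$ for $k\in J$. Let $R_k$ be obtained from
$\CC[u]$ by inverting all $A_l$ with $l\ne k$. It contains
$(1+t^{v_k})/A_k=A_k'/(A_{k^+}\Pi_k)$, and hence the ring \eqref{rankone}. This gives
a birational morphism of smooth varieties $\Spec R_k\to X_{(\s_\bi)_{\{k\}}}$. By
\eqref{triangular},
\[
\Omega=\pm\,du_1\wedge\dots\wedge du_\ell\Big/\prod_{l\notin J}A_l ,
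\]
so $\Omega$ vanishes nowhere on either variety. The morphism is therefore \'etale, and
hence an open immersion. It identifies the two orders of vanishing along $A_k=0$.
\end{proof}

\subsection{Regularity}

\begin{proposition}\label{regular}
The seed $\s_\bi$ is regular.
\end{proposition}

\begin{proof}
Proposition \ref{ring} gives condition (1) of Definition \ref{regdef}. For $k\in J$,
put $i=i_k$ and
\[
I_k=\Delta_i(g_k^{-1}g_\ell)/\Delta_i(g_\ell)\in\up(\s_\bi).
\]
Let $\tilde n_k=h_kn_k^{-1}h_k^{-1}$ and
$y_{>k}=y_{i_{k+1}}(t_{k+1})\cdots y_{i_\ell}(t_\ell)$. By \eqref{gauss},
$I_k=A_k^{-1}\Delta_i(\tilde n_ky_{>k})$. So we must show that
$\Delta_i(\tilde n_ky_{>k})\in1+t^{v_k}\CC[P]$.

We first find a recursion for $\tilde n_k$, valid for all $1\le k\le\ell$. With
$i=i_k$, formula \eqref{gauss} gives
$\tilde n_k=h_kS_i(u_k)^{-1}h_{k-1}^{-1}\tilde n_{k-1}y_i(t_k)$. Take $a$ and $u'$ as in
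the proof of \eqref{gauss}. Then $\tilde n_{k-1}=h_{k-1}x_i(-a)h_{k-1}^{-1}\,n'$ with
$n'\in\cU^i$. By \eqref{sl2},
\[
h_kS_i(u_k)^{-1}x_i(-a)h_{k-1}^{-1}y_i(t_k)
=h_kS_i(u')^{-1}y_i(1/u')h_{k-1}^{-1}
=h_kx_i(1/u')h_k^{-1}=x_i(1/t_k).
\]
Let $\pi_i:\cU\to\cU^i$ be the projection $x_i(c)n'\mapsto n'$. We obtain
\begin{equation}\label{recursion}
\tilde n_k=x_i(1/t_k)\cdot y_i(-t_k)\,\pi_i(\tilde n_{k-1})\,y_i(t_k),
\qquad\tilde n_0=1 .
\end{equation}

For a letter $j$ of $\bi$, let $k(j)$ be its last position $\le k$. If there is none,
let $k(j)$ be its first position in $\bi$. Let $\tau_k$ be the automorphism that
multiplies $E_j$ by $t_{k(j)}$ and $F_j$ by $t_{k(j)}^{-1}$, and fixes the generators
of the letters not in $\bi$. It is conjugation by an element of $H$, so it preserves
every $\Delta_j$. Put $\hat n_k=\tau_k(\tilde n_k)$. Then \eqref{recursion} becomes
\[
\hat n_k=x_i(1)\,y_i(-1)\,
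\pi_i\big(\tau_k\tau_{k-1}^{-1}(\hat n_{k-1})\big)\,y_i(1).
\]
The automorphism $\tau_k\tau_{k-1}^{-1}$ multiplies $E_i$ by $t_k/t_{k^-}$ or by $1$,
and it fixes the other $E_j$. Its action on $\cU$ is polynomial in this factor. By
induction, $\hat n_k$ extends to a morphism $\Spec\CC[P]\to\cU$.

Return to $k\in J$. The element $\tau_k(y_{>k})$ is the product of the
$y_{i_l}(t_l/t_{k(i_l)})$ for $l>k$. Each argument is a monomial in $\CC[P]$, and it is
divisible by $t^{v_k}$ when $i_l=i$. So
$\Delta_i(\tilde n_ky_{>k})=\Delta_i(\hat n_k\,\tau_k(y_{>k}))$ lies in $\CC[P]$.
Modulo $t^{v_k}$ every factor fixes $v_{\omega_i}$, so this polynomial is congruent
to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{words}]
Regularity depends only on the exchange matrix, by Lemma \ref{stable}. By Lemma
\ref{matrices}, the exchange matrices of words are closed under transposition and
include all acyclic sign-skew-symmetric matrices. Now apply Proposition \ref{regular}.
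\end{proof}

\subsection{Sections of line bundles}

Let $Z_\bi=\cP_{i_1}\times^{\cB}\cdots\times^{\cB}\cP_{i_\ell}/\cB$ be the
Bott--Samelson variety, which is smooth and projective. For dominant $\lambda$, each
$\xi\in L(\lambda)^\vee$ defines a section
$(p_1,\dots,p_\ell)\mapsto\xi(p_1\cdots p_\ell v_\lambda)$ of a line bundle
$\cL_\lambda$. We use the following theorem of Kumar and Mathieu, which holds for every
generalized Cartan matrix (\cite[\S8.1]{Ku02}, \cite{Ma88}). If $\bi$ is a reduced word
for $w$, then this construction identifies $H^0(Z_\bi,\cL_\lambda)$ with the dual of
the Demazure module $L_w(\lambda)\subset L(\lambda)$.

The same holds for any word, with a suitable $w$. Indeed, prefixing a letter $i$
induces the space of sections from $\cB$ to $\cP_i$. If $s_iw>w$, the result is the
same as for a reduced word of $s_iw$. If $s_iw<w$, then $L_w(\lambda)$ is already a
$\cP_i$-module, and induction changes nothing. In particular every section comes from
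$L(\lambda)^\vee$.

Put $\Delta^\lambda=\prod_j\Delta_j(g_\ell)^{\lambda_j}$, a monomial in the frozen
variables.

\begin{proposition}\label{image}
A polynomial $F\in\CC[t]$ lies in $\rho_\bi(L(\lambda)^\vee)$ if and only if
$\Delta^\lambda F\in\CC[u]$. Consequently $\rho_\bi(\cO)=\up(\s_\bi)\cap\CC[t]$.
\end{proposition}

\begin{proof}
For $\xi\in L(\lambda)^\vee$, formula \eqref{gauss} gives
\begin{equation}\label{section}
\Delta^\lambda\rho_\bi(\xi)=\xi(g_\ell v_\lambda)\in\CC[u].
\end{equation}
For the converse, the points $[S_{i_1}(u_1),\dots,S_{i_\ell}(u_\ell)]$ and
$[y_{i_1}(t_1),\dots,y_{i_\ell}(t_\ell)]$ form two affine charts of $Z_\bi$. By
\eqref{gauss}, they are glued by \eqref{ansatz}, and $\cL_\lambda$ has transition
function $\Delta^\lambda$. The complement of the first chart is the union of the prime
divisors $\{p_k\in\cB\}$, and each of these meets the second chart. So $F$ and
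$\Delta^\lambda F$ define a section outside a set of codimension two. It extends to
$Z_\bi$, and therefore comes from $L(\lambda)^\vee$. The last statement follows from
Proposition \ref{ring} by letting $\lambda$ grow.
\end{proof}

\section{The canonical basis of a Kac--Moody algebra}\label{KMsec}

\subsection{Independence of the word}

Let $\BB_\bi$ be the set of theta functions of $\s_\bi$ that are polynomials in $t$. By
Theorem \ref{main}(4) and Proposition \ref{image}, it is a basis of $\rho_\bi(\cO)$.
Theta functions are homogeneous for the grading $\deg t_k=\alpha_{i_k}$, since each
$t^{v_k}$ has degree zero.

\begin{lemma}\label{concat}
Let $\bi\bj$ be a concatenation of words, with variables $t$ for $\bi$ and $t'$ for
$\bj$. Let $\vartheta=\vartheta_{(m,m')}$ be a theta function of $\s_{\bi\bj}$.
\begin{enumerate}
\item $\vartheta$ is an $\NN$-linear combination of products
$\vartheta_p(t)\vartheta_{p'}(t')$ of theta functions of $\s_\bi$ and $\s_\bj$. If
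$\vartheta\in\BB_{\bi\bj}$, all the factors lie in $\BB_\bi$ and $\BB_\bj$.
\item The part of $\vartheta$ of lowest total degree in $t'$ is
$\vartheta_m(t)\vartheta_{m'}(t')$. This is also its part of highest total degree
in $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove the indices $k$ for which $k$ is a position of $\bi$ and $k^+$ is a position of
$\bj$. The remaining subseed is $\s_\bi\oplus\s_\bj$. So (1) follows from Proposition
\ref{freeze}(3),(4). Its second sentence holds because no cancellation can occur. The
monomial $t^{v_k}$ has degree $1$ in $t'$ for the removed indices and degree $0$ for the
others. So (2) follows from Proposition \ref{freeze}(2),(4) and homogeneity.
\end{proof}

\begin{construction}\label{basis}
Let $\cO_{\le d}$ be the part of $\cO$ of total degree at most $d$. If $\bi$ is
$d$-long, every number $\xi(F_{j_1}\cdots F_{j_c})$ with $c\le d$ is a coefficient of
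$\rho_\bi(\xi)$. So $\rho_\bi$ is injective on $\cO_{\le d}$, and $\BB_\bi$ pulls back to
a basis $\BB^\bi$ of $\cO_{\le d}$.

Let $\bi$ and $\bj$ both be $d$-long. By Lemma \ref{concat}(2), setting $t'=0$ sends an
element $\vartheta_{(m,m')}$ of $\BB_{\bi\bj}$ to $\vartheta_m$ if $m'=0$, and to zero
otherwise. Hence $\BB^{\bi\bj}=\BB^\bi$. Setting $t=0$ in Lemma \ref{concat}(1) then
shows that every element of $\BB^\bi$ is an $\NN$-linear combination of $\BB^\bj$. The
same holds with $\bi$ and $\bj$ exchanged. A matrix over $\NN$ whose inverse is also
over $\NN$ is a permutation matrix, so $\BB^\bi=\BB^\bj$. Letting $d$ grow, we obtain a
basis $\BB$ of $\cO$ that depends on no choices.
\end{construction}

\subsection{Adding a letter}

The action of the $E_i$ will be controlled by the following lemma.

\begin{lemma}\label{letter}
Let $\Phi\in\CC[u_1,\dots,u_\ell]$ be a theta function of $\s_\bj$, and let $i\in I$.
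Give the word $(i)\bj$ the coordinates $u_0,u_1,\dots,u_\ell$. Then the same polynomial
$\Phi$ is a scalar multiple of a theta function of $\s_{(i)\bj}$.
\end{lemma}

\begin{proof}
First add the letter on the right. The functions $t_1,\dots,t_\ell$ of $u$ do not change,
and $\s_\bj\oplus\s_{(i)}$ is a subseed of $\s_{\bj(i)}$. So $\Phi$ is a theta function
of this subseed. It lies in $\up(\s_{\bj(i)})$ by Proposition \ref{ring}. By Corollary
\ref{extend} it is a theta function of $\s_{\bj(i)}$.

To pass from right to left, consider the anti-involution of $\fg$ that fixes the Cartan
subalgebra and exchanges $E_j$ with $-F_j$. The module $L(\omega_j)$ has a contravariant
form for it with $(v_{\omega_j},v_{\omega_j})=1$. Every $S_{j'}(u)$ is self-adjoint for
this form, so for any word
\[
\Delta_j\big(S_{i_1}(u_1)\cdots S_{i_\ell}(u_\ell)\big)
=\Delta_j\big(S_{i_\ell}(u_\ell)\cdots S_{i_1}(u_1)\big).
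\]
By Proposition \ref{ring}, reversing the variables $u$ is therefore an isomorphism
$\up(\s_\bi)\to\up(\s_{\bi^\rev})$, where $\bi^\rev$ is the reversed word. By Theorem
\ref{main}(6) it preserves theta functions up to scalars. Now reverse $\bj$, add $i$ on
the right, and reverse again.
\end{proof}

\subsection{Proofs of Theorem \ref{KM} and Corollary \ref{tensor}}

\begin{proof}[Proof of Theorem \ref{KM}]
Throughout, $\bj$ is a word that is $d$-long for a $d$ exceeding all the degrees under
consideration.

\emph{Step I. The characterization of $\BB$, and part (5).}
Let $\bi$ be any word, and set $t'=0$ for the word $\bi\bj$. By Lemma \ref{concat}(2),
$\rho_\bi$ maps the elements of $\BB$ that it does not kill injectively into $\BB_\bi$.
They span $\rho_\bi(\cO)$, so this map is onto $\BB_\bi$. Conversely, if $\rho_\bj(\xi)$
is a theta function then $\xi\in\BB$, by Construction \ref{basis}. This gives uniqueness.

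Let $c_l\in N$ be the coordinate function $m\mapsto m_l$. The function $\vartheta_m$ is a
polynomial exactly when $c_l(\vartheta_m)\ge0$ for all $l$. By Theorem \ref{main}(3) this
says that $m(\vartheta^\vee_{c_l})\ge0$ for all $l$. So we may take $\Xi_\bi$ to be the
cone dual to the exponents of the Laurent polynomial $\sum_l\vartheta^\vee_{c_l}$.

\emph{Step II. Part (1).}
For the product, apply Theorem \ref{main}(1) to $\s_\bj$. The map $\rho_{\bj\bj}$ is the
coproduct followed by $\rho_\bj\otimes\rho_\bj$. So the statement for the coproduct is
Lemma \ref{concat}(1).

\emph{Step III. Part (2).}
Reversing the variables $t$ takes $\rho_\bj(\xi)$ to $\rho_{\bj^\rev}(\xi^*)$. By
\eqref{wordseed} it matches the forms $e_k$ of the two words, and it matches the $v_k$ up
to sign. So it is an isomorphism $\up(\s_\bj)\to\up(\s_{\bj^\rev})$. By Theorem
\ref{main}(6) it sends each theta function to a multiple of a theta function. Both have
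coefficients in $\NN$, and each has a coefficient equal to $1$, so the multiple is $1$.
Thus $\BB^*=\BB$.

Now use the word $(i)\bj$, with first variable $t_0$. For $b\in\BB$,
\[
\rho_{(i)\bj}(b)=\sum_at_0^a\,\rho_\bj(\partial_i^ab/a!).
\]
This is a theta function $\vartheta_{(m_0,m')}$. By Lemma \ref{concat}(2), its part of
highest degree in $t_0$ is $t_0^{m_0}\vartheta_{m'}$. So $m_0=\varepsilon_i(b)$, and the
element $\bar b=\partial_i^{m_0}b/m_0!$ lies in $\BB\cap\ker\partial_i$. Moreover the map
\[
\BB\to\NN\times(\BB\cap\ker\partial_i),\qquad b\mapsto(\varepsilon_i(b),\bar b),
\]
is injective. It follows that $\ker\partial_i^a$ is spanned by the $b$ with
$\varepsilon_i(b)<a$.

Let $\xi_i\in\cO$ be dual to $F_i$. The derivation $\partial_i$ is locally nilpotent and
$\partial_i\xi_i=1$, so $\cO$ is a polynomial ring in $\xi_i$ over $\ker\partial_i$.
Comparing dimensions in each weight shows that the map above is bijective. If
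$\varepsilon_i(b)=a>0$, let $b'$ correspond to $(a-1,\bar b)$. Then
$\partial_i^{a-1}(\partial_ib-ab')=a!\,\bar b-a!\,\bar b=0$.

\emph{Step IV. Part (3).}
The subspace $L(\lambda)^\vee\subset\cO$ is the image under $*$ of
$\bigcap_i\ker\partial_i^{\lambda_i+1}$. By (2) it is spanned by a subset of $\BB$. For a
reduced word $\bi$ of $w$, the kernel of $\rho_\bi$ on $L(\lambda)^\vee$ is the
annihilator of $L_w(\lambda)$. By Step I it is also spanned by a subset of $\BB$.
Dualizing gives (3).

\emph{Step V. Part (4).}
The operator $F_i^a/a!$ is transpose to $\partial_i^a/a!$. The latter has entries in
$\NN$, by the formula for $\rho_{(i)\bj}(b)$ in Step III and Lemma \ref{concat}(1).

For $E_i$, let $b\in\BB\cap L(\lambda)^\vee$, and let $j_1,\dots,j_\ell$ be the letters of
$\bj$. By \eqref{section} and Proposition \ref{freeze}(1), the polynomial
\[
\Phi=b\big(S_{j_1}(u_1)\cdots S_{j_\ell}(u_\ell)v_\lambda\big)
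\]
is a theta function of $\s_\bj$. By Lemma \ref{letter} it is a multiple of a theta
function of $\s_{(i)\bj}$. We express it in the torus coordinates $t_0,t_1,\dots,t_\ell$
of the longer word. Here $t_0=1/u_0$, and \eqref{sl2} gives
$S_i(u_0)^{-1}y_i(t_0)=t_0^{H_i}x_i(1/t_0)$. Multiply \eqref{gauss} for $(i)\bj$ on the
left by $S_i(u_0)^{-1}$. Since $b$ is a weight vector, we find
\[
\Phi/\Delta^\lambda
=t_0^{\,c}\;b\big(x_i(1/t_0)\,y_{j_1}(t_1)\cdots y_{j_\ell}(t_\ell)v_\lambda\big)
=\sum_{a\ge0}t_0^{\,c-a}\rho_\bj(b\circ E_i^a/a!)
\]
for an integer $c$, where $\Delta^\lambda$ is the frozen monomial of $(i)\bj$. By
Proposition \ref{freeze}(1) this is still a multiple of a theta function. Its part of
highest degree in $t_0$ is $t_0^{\,c}\rho_\bj(b)$, so the multiple is $1$ by Lemma
\ref{concat}(2). By Lemma \ref{concat}(1), each polynomial $\rho_\bj(b\circ E_i^a/a!)$ is
an $\NN$-linear combination of theta functions of $\s_\bj$. There is no cancellation, so
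these lie in $\BB_\bj$. Hence $b\circ E_i^a/a!$ is an $\NN$-linear combination of $\BB$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tensor}]
The space of coinvariants is the quotient of $U(\fn_-)$ by
\[
\sum_iF_i^{\mu_i+1}U(\fn_-)+\sum_iU(\fn_-)F_i^{\lambda_i+1}.
\]
Its graded dual consists of the $\xi$ with $\xi\in L(\lambda)^\vee$ and
$\xi^*\in L(\mu)^\vee$. By Theorem \ref{KM}(2),(3) this space is spanned by a subset of
$\BB$.

The elements $b\in\BB$ of degree $\beta$ correspond to the lattice points $m\in\Xi_\bi$
with $\sum m_k\alpha_{i_k}=\beta$. These form a bounded set, since $m_k\ge0$ on
$\Xi_\bi$. Let $o_j\in N$ be the linear form that gives the exponent of the frozen
variable $\Delta_j(g_\ell)$. Solving \eqref{triangular} for $u$ never requires dividing by
a frozen variable. So the order of vanishing along $\Delta_j(g_\ell)=0$ in
$\Spec\CC[u]$ is the valuation $o_j$. By Proposition \ref{image}, $b\in L(\lambda)^\vee$
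exactly when $o_j(\vartheta_m)\ge-\lambda_j$ for all $j$. Applying this to $\bi^\rev$ and
reversing the variables $t$ gives forms $o_j'\in N$ such that $b^*\in L(\mu)^\vee$ exactly
when $o_j'(\vartheta_m)\ge-\mu_j$ for all $j$. By Theorem \ref{main}(3) these conditions
read
\[
m(\vartheta^\vee_{o_j})\ge-\lambda_j,\qquad m(\vartheta^\vee_{o_j'})\ge-\mu_j .
\]
Each is a finite system of linear inequalities.
\end{proof}

\appendix

\section{Exchange matrices and duality}\label{app}

Let $B=(b_{jk})$ be an integer matrix with zero diagonal. The \emph{principal seed}
$\s_B$ has a lattice $M$ with basis $f_k,f_k'$ for $k\in J$. Its form $e_k$ is the
coordinate of $f_k$, and $v_k=\sum_jb_{jk}f_j+f_k'$. Its exchange matrix is $B$.

\begin{lemma}\label{stable}
Whether a seed is regular depends only on its exchange matrix.
\end{lemma}

\begin{proof}
For a lattice $\Lambda$, let $\s\oplus\Lambda$ be the seed on $M\oplus\Lambda$ with the
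same vectors. Then $\up(\s\oplus\Lambda)=\up(\s)\otimes\CC[\Lambda]$, so
$\s\oplus\Lambda$ is regular exactly when $\s$ is.

Let $M_0=\bigcap_ke_k^\perp$, and write $v_k=\sum_jb_{jk}f_j+p_k$ with $p_k\in M_0$.
Choose $n_j\in N$ with $\langle n_j,v_k\rangle=\delta_{jk}$. On $M\oplus\ZZ^J$, apply
in turn the automorphisms
\[
(m,a)\mapsto\big(m,\ a+(\langle n_j,m\rangle)_j\big),\qquad
(m,a)\mapsto\Big(m-\sum_ka_kp_k,\ a\Big).
\]
Both preserve each form $e_k$. Together they send $(v_k,0)$ to
$(\sum_jb_{jk}f_j,f_k')$, where $(f_k')$ is the standard basis of $\ZZ^J$. Hence
$\s\oplus\ZZ^J\cong\s_B\oplus M_0$.
\end{proof}

\begin{lemma}\label{matrices}
The exchange matrix of $\s_\bi^\vee$ is that of the reversed word for the transposed
Cartan matrix. Every acyclic sign-skew-symmetric matrix is the exchange matrix of a word.
\end{lemma}

\begin{proof}
By \eqref{wordseed}, the exchange matrix of $\s_\bi$ is
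\[
b_{jk}=\begin{cases}
1&\text{if }j^+=k,\\
-1&\text{if }k^+=j,\\
a_{i_ji_k}&\text{if }j<k<j^+<k^+,\\
-a_{i_ji_k}&\text{if }k<j<k^+<j^+,\\
0&\text{otherwise.}
\end{cases}
\]
Regard an index $k$ as the interval $[k,k^+]$. Reversing the word exchanges the first two
cases, and it exchanges the next two. Exchanging $j$ with $k$ has the same effect, and
also transposes the Cartan matrix. The exchange matrix of the dual seed is the transpose,
so this proves the first statement.

Let $B$ be acyclic and sign-skew-symmetric of size $r$. Order its indices so that
$b_{jk}\le0$ for $j<k$, and put $a_{jk}=-|b_{jk}|$ for $j\ne k$. With $a_{jj}=2$ this is a
generalized Cartan matrix, and $B$ is the exchange matrix of the word
$(1,\dots,r,1,\dots,r)$.
\end{proof}

\end{document}
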